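\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\inj}{inj}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\numberwithin{proposition}{section}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp Sobolev and X-ray Inequalities]{Sharp Sobolev and X-ray
Inequalities on Manifolds with no Interior Conjugate Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among manifolds of given volume whose geodesics are unique and free of
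interior conjugate points, the round hemisphere has the largest constant
in Morrey's inequality for every exponent, and the smallest first
Dirichlet eigenvalue. The geodesic X-ray transform on any such manifold
has exactly the Euclidean norm at the endpoint exponent. No curvature
bound is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a smooth Riemannian manifold of dimension $n+1\geq2$,
without boundary and not necessarily complete. We call $\Omega$
\textit{admissible} if for each $z\in\Omega$ the map $\exp_z$ is an
injective local diffeomorphism on its maximal domain in $T_z\Omega$.
Complete simply connected manifolds without conjugate points are
admissible. So are interiors of compact simple manifolds, balls of
radius at most half the injectivity radius, and all open subsets of
admissible manifolds. Conjugate points at the boundary, or at infinity,
are allowed. In particular every non-trapping asymptotically hyperbolic
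(AH) manifold without interior conjugate points is admissible. Indeed, it
is exhausted by convex compact sets and has no closed geodesic, so it is
simply connected. The open round hemisphere is admissible as well, and in
its case \textit{every} geodesic joins two conjugate boundary points.

Write $V_0=\frac12|\Sp^{n+1}|$ for the volume of the unit hemisphere. Our
main result says that the hemisphere is extremal in this class.

\begin{theorem}\label{thm:sobolev}
Let $\Omega$ be admissible, with finite volume $V_0R^{n+1}$, and let
$u\in C_c^\infty(\Omega)$.
\begin{enumerate}[(a)]
\item For every $p$ with $n+1<p<\infty$,
\[
\sup|u|\leq |\Sp^n|^{-\frac1p}
\Big(\int_0^{\pi/2}(\sin r)^{-\frac{n}{p-1}}\,dr\Big)^{1-\frac1p}
R^{1-\frac{n+1}{p}}\,\|\nabla u\|_{L^p}.
\]
\item $(n+1)\|u\|_{L^2}^2\leq R^2\|\nabla u\|_{L^2}^2$. If $\Omega$ is the
interior of a compact connected Riemannian manifold with smooth boundary
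whose first Dirichlet eigenvalue is $(n+1)/R^2$, then $\Omega$ is a round
hemisphere.
\end{enumerate}
The constants are the optimal ones for the hemisphere. They cannot be
improved even for domains in simple AH manifolds.
\end{theorem}

As in \cite{GGSU}, an AH manifold is \textit{simple} if it is non-trapping
and has no boundary conjugate points, meaning that no nontrivial Jacobi
field tends to zero at both ends of a geodesic.

Our second result concerns the X-ray transform $If(\g)=\int_\g f$. It is a
function on the set $\cG$ of maximal oriented geodesics, which carries the
Liouville measure $\mu$. Put
\[
\kappa=\int_0^\pi\sin^nx\,dx=|\Sp^{n+1}|/|\Sp^n|.
\]

\begin{theorem}\label{thm:xray}
On every admissible manifold,
\begin{equation}\label{xray}
\int_\cG|If|^{n+2}\,d\mu\leq\frac{2\pi^{n+1}}{\kappa}\,
\|f\|_{L^{(n+2)/2}}^{n+2},
\end{equation}
and on none of them can the constant be lowered. A non-trapping AH surface
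satisfies \eqref{xray} if and only if it has no interior conjugate points.
\end{theorem}

The question behind these results comes from \cite{EG}. There
Eptaminitakis and Graham construct non-trapping AH manifolds that have
boundary conjugate points but no interior ones, by inserting a spherical
cap of critical size into a negatively curved space. Thus the absence of
interior conjugate points is strictly weaker than simplicity. Their
examples, like those of Gulliver \cite{Gul}, also contain regions of
positive curvature, where comparison with Euclidean space fails. It is
natural to ask how much analytic control the weaker hypothesis gives by
itself. Theorem~\ref{thm:sobolev} shows that, for these inequalities,
large spherical caps are the worst that can occur.
Theorem~\ref{thm:xray} shows that in dimension two the norm of the X-ray
transform detects interior conjugate points exactly, and does not see
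those at the boundary.

Sharp estimates without curvature assumptions go back to the inequality
of Berger and Kazdan \cite[Appendices D and E]{Bes}, \cite{Ber}. Croke
\cite{Cro80} used it to prove that the hemisphere has the smallest
isoperimetric ratio among domains whose geodesics minimize. That is the
case $p=1$ of the Sobolev theory. Symmetrization then gives inequalities
for $p>1$, but not the sharp ones, because the smaller caps in a hemisphere
are not isoperimetrically extremal. In Euclidean space the sharp forms of
(a) and (b) are due to Talenti \cite{Tal} and to Faber and Krahn. The best
constant in \eqref{xray} was found by Christ \cite{Chr} for the plane and
by Drouot \cite{Dro14} for $\R^{n+1}$; see \cite{Dro15} for the other
spaces of constant curvature. We know of no earlier sharp form of
\eqref{xray} in variable curvature.

We mention two consequences. In the limit $p\to\infty$, with $u$
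approximating the distance to the boundary, (a) says that a ball of radius
$r\leq\frac12\inj$ has volume at least $V_0(2r/\pi)^{n+1}$. This inequality
was conjectured by Berger and Croke \cite[Section 6]{CK}, and
\cite{Cro09,CCLW} contain partial results for surfaces. Part (a) for finite
$p$ is a stronger statement, since it constrains the level sets of
arbitrary functions and not only distance spheres. Next, let $\lambda_1$
be the first Dirichlet eigenvalue and $\mu_2\leq\mu_3$ the first two
nonzero Neumann eigenvalues. Hersch \cite{Her} proved that every compact
Riemannian disc of area $A$ satisfies
$\lambda_1^{-1}+\mu_2^{-1}+\mu_3^{-1}\geq 3A/4\pi$. Combining this with
(b), in the way that \cite{Cro09} uses it, gives the following.

\begin{corollary}
If a compact Riemannian disc of area $A$ has admissible interior, then
$\mu_2\leq4\pi/A\leq\lambda_1$, and $\mu_2=\lambda_1$ only for a round
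hemisphere.
\end{corollary}

For small metric balls the inequality $\mu_2\leq\lambda_1$ was conjectured
by Croke; see \cite{CCLW}. We do not determine the equality cases in (a) or
in \eqref{xray}, and we do not treat exponents $1<p\leq n+1$ other than
$2$.

The proofs compare the volume of $\Omega\times\Omega$ with integrals of
Jacobians along geodesics, as in \cite{Cro80} and \cite{KK}.
Inequality \eqref{xray} needs only the Berger--Kazdan inequality and its
invariance under changes of time. For (b) we prove a weighted logarithmic
version of that inequality and convert it into a Riccati inequality. Part
(a) is harder. We deform the weights along a one-parameter family modeled
on the projective transformations of the hemisphere, and obtain a
differential inequality in the parameter. Each geodesic then has to be
treated at a scale depending on how high $u$ climbs along it. Since $u$
may rise and fall many times, the scale has to vary along a single
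geodesic. Proposition~\ref{prop:crest} makes this possible.

Section~\ref{sec:line} contains the inequalities along one geodesic. In
Section~\ref{sec:first} we prove Theorem~\ref{thm:xray} and part (b) of
Theorem~\ref{thm:sobolev}. Part (a) is proved in
Section~\ref{sec:morrey}, and sharpness in the AH class in
Section~\ref{sec:AH}.

\section{Inequalities Along a Geodesic}\label{sec:line}

\subsection{Jacobians}

Geodesics have unit speed throughout. In an admissible manifold a geodesic
meets each small convex ball in at most one segment, by injectivity of the
exponential map. Hence geodesics leave every compact set, and $\cG$ is
covered by countably many local cross sections of the geodesic flow. The
measure $\mu$ is characterized by Santal\'o's formula
\[
\int_\cG\int_\g \phi(\g'(s))\,ds\,d\mu
=\int_\Omega\int_{S_z\Omega}\phi(v)\,dv\,d\Vol(z).
\]
The crossings of a hypersurface are distributed according to the
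\textit{flux measure} $\cos\theta\,dv\,dA$, where $\theta\in[0,\pi/2]$ is
the angle between $v$ and the normal line.

Let $J_\g(s,t)$ be the absolute value of the determinant at time $t$ of the
normal Jacobi tensor that vanishes at time $s$ with derivative the
identity. It is the volume density in polar coordinates centered at
$\g(s)$. Since $\exp_z$ is injective, for every $W\geq0$
\begin{equation}\label{polar}
\int_{S_z\Omega}\int_{\g_v}J_{\g_v}(0,t)\,W(\g_v(t))\,dt\,dv
\leq2\int_\Omega W.
\end{equation}
The factor $2$ accounts for the two signs of $t$.

We call a continuous function $J$ on $I\times I$, with $I$ a compact
interval, a \textit{disconjugate kernel} if there is a positive continuous
function $\psi$ such that
\[
J(s,t)\geq j(s,t)^n,\qquad
j(s,t)=\psi(s)\psi(t)\Big|\int_s^t\psi^{-2}\Big|.
\]
We associate to it the positive continuous function
\[
P(s)=\kappa^{-1}\int_IJ(s,t)\,dt.
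\]
On a half great circle of the unit sphere, $P=1$. The following lemma is
the usual first step of the Berger--Kazdan argument.

\begin{lemma}\label{lem:kernel}
The restriction of $J_\g$ to a compact interval is a disconjugate kernel.
If $J$ is disconjugate and $\rho>0$ is continuous, then
$(\rho(s)\rho(t))^{n/2}J(s,t)$ is disconjugate with respect to the new
time $\tilde s=\int\rho\,ds$.
\end{lemma}

\begin{proof}
Let $D$ be the normal Jacobi tensor vanishing at a point slightly before
the interval. In a parallel frame, the tensor defining $J_\g(s,t)$ is
$D(t)\big(\int_s^t(D^TD)^{-1}\big)D(s)^T$. Minkowski's determinant
inequality gives the first claim with $\psi=|\det D|^{1/n}$. For the
second, replace $\psi$ by $\psi\sqrt\rho$.
\end{proof}

\subsection{A Logarithmic Inequality}

Set
\[
\alpha=\frac{n+1}{2},\qquad\beta=\alpha+1.
\]
The first inequality below is a form of the Berger--Kazdan inequality, and
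we follow Kazdan's use of Jensen's inequality. The second is the one that
leads to Theorem~\ref{thm:sobolev}.

\begin{lemma}\label{lem:log}
Let $J$ be disconjugate on $I$. Let $x=x(s)$ map a compact subinterval of
$I$ onto $[0,\pi]$, and suppose that it is piecewise $C^1$ with $x'$
bounded below by a positive constant. Regard $P$ and $x'$ as functions of
$x$. Then
\begin{align}
\int_0^\pi\log P\,dx+(n+1)\int_0^\pi\log x'\,dx&>0,\label{log1}\\
\int_0^\pi\sin^2x\,\log P\,dx+\alpha\int_0^\pi\log x'\,dx&>0.\label{log2}
\end{align}
\end{lemma}

\begin{proof}
Let $h(x)$ be $1$ or $\sin^2x$, and put
\[
k(x,y)=(h(x)+h(y))|\sin(x-y)|^n,\qquad k_1(x)=\int_0^\pi k(x,y)\,dy.
\]
We first show that
\begin{equation}\label{balance}
Q(\xi):=\int_0^\xi\!\!\int_\xi^\pi k(x,y)\frac{\sin x\sin y}{\sin(y-x)}
\,dy\,dx=\tfrac12k_1(\xi)\sin^2\xi .
\end{equation}
Write $S=\sin\xi$ and $C=\cos\xi$. We have $Q(0)=0$, and since $h$ has
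period $\pi$,
\[
Q'(\xi)=S\int_0^\pi\big(h(\xi)+h(\xi+y)\big)\sin(\xi+y)\sin^{n-1}y\,dy.
\]
If $h=1$, then $k_1=2\kappa$ and $Q'=2\kappa SC$. If $h=\sin^2$, we use
$\int_0^\pi\cos^2y\sin^ny\,dy=\kappa/(n+2)$ to obtain
\[
k_1=\frac{\kappa\,(n+1+2S^2)}{n+2},\qquad
Q'=\frac{\kappa\,SC\,(n+1+4S^2)}{n+2}.
\]
In both cases \eqref{balance} follows.

Let $b=1/x'$. Let $\hat j$ be the kernel formed in the variable $x$ from
$\hat\psi=\psi/\sqrt b$, so that $j=\sqrt{b(x)b(y)}\,\hat j(x,y)$. Define
the integrable function $w$ by $\hat\psi^{-2}=e^w\csc^2x$. For $0<x<y<\pi$
let $\langle\,\cdot\,\rangle$ denote the mean over $[x,y]$ with weight
$\csc^2$, whose total mass is $\sin(y-x)/(\sin x\sin y)$. Then
\[
\log\frac{\hat j(x,y)}{\sin(y-x)}
=\log\langle e^w\rangle-\frac{w(x)+w(y)}2
\geq\langle w\rangle-\frac{w(x)+w(y)}2 .
\]
By \eqref{balance}, the right side has integral zero against $k$ over
$\{x<y\}$. Since $w$ is unbounded, it is not constant, and therefore
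\begin{equation}\label{logj}
\int_0^\pi\!\!\int_0^\pi h(x)|\sin(x-y)|^n
\log\frac{\hat j(x,y)}{|\sin(x-y)|}\,dy\,dx>0.
\end{equation}

Finally,
$\kappa P\geq b(x)^{n/2}\int_0^\pi\hat j(x,y)^n\,b(y)^{(n+2)/2}\,dy$.
Apply Jensen's inequality with the probability measure
$\kappa^{-1}|\sin(x-y)|^ndy$, multiply by $h(x)$, and integrate. By
\eqref{logj},
\[
\int_0^\pi h\log P\,dx>
\int_0^\pi\Big(\frac{n+2}{2\kappa}\,k_1-h\Big)\log b\,dx.
\]
The expression in parentheses equals $n+1$ if $h=1$, and $\alpha$ if
$h=\sin^2$.
\end{proof}

\subsection{Riccati Inequalities}

\begin{lemma}\label{lem:riccati}
Let $J$ be disconjugate on $I=[0,L]$, let $0<\ell_1<\dots<\ell_K$, and put
$\omega_i=\alpha\ell_i^{n+3}$. There are a point $s_0\in I$ and functions
$Y_i\in C^1(I)$ with $Y_i(s_0)=0$, $Y_i'>0$ and
\begin{equation}\label{riccati}
Y_i'\geq\frac{Y_i^2}{\omega_i}
+\ell_i^{n+1}\Big(\alpha-\log\frac{P}{\ell_i^{n+1}}\Big)
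\geq\frac{Y_i^2}{\omega_i}+\beta\ell_i^{n+1}-P .
\end{equation}
\end{lemma}

\begin{proof}
For $s_0\in I$ let $\vartheta_i$ be the increasing solution on $I$ of
\[
\vartheta_i'=\ell_i^{-1}\big(\ell_i^2P^{-1/\alpha}\big)^{\cos^2\vartheta_i},
\qquad\vartheta_i(s_0)=0.
\]
Let $E_+$ be the set of $s_0$ such that $\vartheta_i(L)\geq\pi/2$ for some
$i$. Let $E_-$ be the set of $s_0$ such that $\vartheta_i(0)\leq-\pi/2$ for
some $i$. Both sets are closed, $L\notin E_+$, and $0\notin E_-$.

We claim that they are disjoint. Otherwise we can join a solution that
runs from $-\pi/2$ to $0$ to one that runs from $0$ to $\pi/2$, possibly
with a different index. On each piece, $x=\vartheta_i+\pi/2$ satisfies
\[
\alpha\log x'=-\alpha\cos(2x)\log\ell_i-\sin^2x\,\log P.
\]
The function $\cos2x$ has integral zero over each of $[0,\pi/2]$ and
$[\pi/2,\pi]$. So the left side of \eqref{log2} vanishes, which is a
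contradiction.

As $I$ is connected, some $s_0$ lies in neither set, and then
$|\vartheta_i|<\pi/2$ on $I$ for every $i$. Put
$Y_i=\alpha\ell_i^{n+2}\tan\vartheta_i$. Using $e^y\geq1+y$,
\[
Y_i'=\alpha\ell_i^{n+1}\sec^2\vartheta_i\,
\big(\ell_i^2P^{-1/\alpha}\big)^{\cos^2\vartheta_i}
\geq\alpha\ell_i^{n+1}\big(\sec^2\vartheta_i+\log(\ell_i^2P^{-1/\alpha})\big).
\]
This is the first inequality in \eqref{riccati}. The second follows from
$\log y\leq y-1$.
\end{proof}

Now let $U$ be a Lipschitz function on $I$ that vanishes at the endpoints,
is positive between them, and is strictly monotone on each of finitely many
intervals covering $I$. A \textit{crest at level $t\geq0$} is a connected
component of $\{U\geq t\}$. Any two crests are nested or disjoint. Write
$C(s)$ for the crest at level $U(s)$ that contains $s$.

\begin{proposition}\label{prop:crest}
Let $J$ be disconjugate on $I$. Let $\Lambda$ be a function on the set of
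crests, with values in a compact subset of $(0,\infty)$, that is
nondecreasing with respect to inclusion. Put $\ell(s)=\Lambda(C(s))$. If $a$
is a Lipschitz function of $U$ vanishing where $U=0$, then
\begin{equation}\label{crest}
\int_I\Big(\alpha\ell^{n+3}(a')^2+(P-\beta\ell^{n+1})\,a^2\Big)\,ds\geq0.
\end{equation}
\end{proposition}

\begin{proof}
By rounding $\Lambda$ monotonically and passing to the limit, we may assume
that it takes finitely many values $\ell_1<\dots<\ell_K$. Take $s_0$ and
$Y_i$ from Lemma~\ref{lem:riccati}, and define
\[
\Gamma_k=\max_{i\leq k}\Big(\beta\ell_i^{n+1}+\frac{Y_i^2}{\omega_i}\Big),
\qquad Z_k(s)=\int_{s_0}^s(\Gamma_k-P)_+ .
\]
Clearly $Z_{k+1}-Z_k$ is nondecreasing. We claim that also
\begin{equation}\label{Zk}
Z_k'\geq\frac{Z_k^2}{\omega_k}+\beta\ell_k^{n+1}-P.
\end{equation}
It is enough to show that
$|Z_k|\leq F:=\big(\omega_k(\Gamma_k-\beta\ell_k^{n+1})\big)^{1/2}$. For
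$s>s_0$ we have $F\geq Y_k>0$, so $F$ is locally Lipschitz there. At almost
every such $s$, if $i\leq k$ attains the maximum in $\Gamma_k$, then
\[
FF'=\frac{\omega_k}{\omega_i}Y_iY_i',\qquad
F^2\leq\frac{\omega_k}{\omega_i}Y_i^2 .
\]
Hence $F'\geq Y_i'$. Also $Y_i'\geq(\Gamma_k-P)_+=Z_k'$, by \eqref{riccati}
and the positivity of $Y_i'$. Thus $0\leq Z_k\leq F$ for $s\geq s_0$. The
case $s\leq s_0$ follows by reflection, and \eqref{Zk} is proved.

Let $D_k=\{\ell\leq\ell_k\}$. If $s\in D_k$, then $C(s)\subset D_k$ by the
monotonicity of $\Lambda$. Every crest contains one of the finitely many
local maxima of $U$. Therefore $D_k$ is a finite disjoint union of
intervals, each of which is an increasing union of crests. At the two ends
of such an interval $U$ takes the same value, and hence so does $a$. Since
$Z_{k+1}-Z_k$ is nondecreasing,
\[
\int_{D_k}\big(a^2(Z_{k+1}-Z_k)\big)'\geq0.
\]
It follows that
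\[
\sum_{k=1}^K\int_{\{\ell=\ell_k\}}(a^2Z_k)'
=\int_I(a^2Z_K)'-\sum_{k=1}^{K-1}\int_{D_k}\big(a^2(Z_{k+1}-Z_k)\big)'
\leq0.
\]
On the other hand, \eqref{Zk} gives
$(a^2Z_k)'\geq-\omega_k(a')^2+(\beta\ell_k^{n+1}-P)a^2$. This proves
\eqref{crest}.
\end{proof}

\section{The X-ray Transform and the First Eigenvalue}\label{sec:first}

\subsection{The X-ray Transform}

\begin{proof}[Proof of Theorem \ref{thm:xray}]
For a disconjugate kernel on an interval of length $L$, apply \eqref{log1}
with $x$ affine. Jensen's inequality gives $\int P\geq L(L/\pi)^{n+1}$. By
the change of time in Lemma~\ref{lem:kernel}, every positive continuous
$\rho$ on a compact geodesic segment therefore satisfies
\[
\iint(\rho(s)\rho(t))^{\frac{n+2}2}J_\g(s,t)\,ds\,dt
\geq\frac{\kappa}{\pi^{n+1}}\Big(\int\rho\Big)^{n+2}.
\]
For $f\in C_c(\Omega)$, take $\rho=|f|+\e$ on a segment containing the
support of $f\circ\g$, and let $\e\to0$. Integrate over $\cG$, using
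Santal\'o's formula and \eqref{polar} with $W=|f|^{(n+2)/2}$. This gives
\eqref{xray} for such $f$, and the general case follows by density.

On $\R^{n+1}$ the function $f(z)=(1+|z|^2)^{-1}$ has
$\int f^{(n+2)/2}=V_0$. On a line at distance $b$ from the origin,
$If=\pi(1+b^2)^{-1/2}$, so $\int(If)^{n+2}d\mu=\pi^{n+1}|\Sp^n|V_0$. Thus
equality holds in \eqref{xray}. Truncating $f$ and rescaling it into small
normal coordinate balls shows that the constant cannot be lowered on any
$\Omega$.

It remains to show that \eqref{xray} fails on a non-trapping AH surface
with interior conjugate points. Here $n=1$ and the constant is $\pi^2$. Let
$\g:[0,L]\to\Omega$ have a pair of conjugate points in $(0,L)$. Write the
two standard solutions of its scalar Jacobi equation as $\psi\cos\theta$
and $\psi\sin\theta$, where $\theta(0)=0$ and $\theta'=\psi^{-2}$. Then
$\theta(L)>\pi$. So there is $0\leq\chi\in C_c(0,\theta(L))$ with
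$\sum_{k\in\mathbb Z}\chi(\theta+k\pi)=1$ for all $\theta$. By continuity
$\chi$ takes values strictly between $0$ and $1$, and hence
$\int\chi^{3/2}<\pi$. Put
\[
\Phi(t,y)=\frac{\chi(\theta(t))}{\psi(t)^2+y^2}.
\]
Then $\iint\Phi^{3/2}=2\int\chi^{3/2}<2\pi$. Along the Jacobi field
$y=\psi(a\cos\theta+b\sin\theta)$ we have
$\int\Phi\,dt=\pi(1+a^2+b^2)^{-1/2}$. Consequently
\begin{equation}\label{violate}
2\int_{\R^2}\Big(\int\Phi\,dt\Big)^3da\,db=4\pi^4
>\pi^2\Big(\iint\Phi^{3/2}\Big)^2 .
\end{equation}
Cut $\Phi$ off for large $|y|$, keeping this inequality strict.

Let $f_\e$ be the push-forward of $\Phi(t,y/\e)$ under the Fermi
coordinates along $\g$. The geodesic is not closed, so it has only finitely
many self-intersections on $[0,L]$, all transversal. Hence
$\int f_\e^{3/2}=\e\iint\Phi^{3/2}+O(\e^2)$. The geodesics with initial
data $(y,y')=\e(a,b)$ follow $\e$ times the corresponding Jacobi field up
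to $o(\e)$, and their measure is $\e^2(1+o(1))\,da\,db$. Counting both
orientations, $\liminf\e^{-2}\int(If_\e)^3d\mu$ is at least the left side
of \eqref{violate}. So \eqref{xray} fails for small $\e$.
\end{proof}

\subsection{The First Eigenvalue}

\begin{proof}[Proof of Theorem \ref{thm:sobolev}(b)]
Scale so that $R=1$. Define $P_\g(s)=\kappa^{-1}\int J_\g(s,t)\,dt$, the
integral being over the whole maximal geodesic. Since
$V_0=\kappa|\Sp^n|/2$, inequality \eqref{polar} says that the mean of
$P_{\g_v}(0)$ over each $S_z\Omega$ is at most $1$.

Let $b$ be a compactly supported Lipschitz function on $\g$. Apply
Lemma~\ref{lem:riccati} with $K=1$ and $\ell_1=1$ on a segment containing
its support, and integrate $(b^2Y_1)'$. Because
$P_\g\geq\max(1+\log P_\g,0)\geq1+\log P_\g$, we obtain
\begin{equation}\label{forms}
\begin{split}
Q_\g(b)&:=\int\alpha(b')^2+(P_\g-\beta)b^2\\
&\geq\int\alpha(b')^2+\big(\max(1+\log P_\g,0)-\beta\big)b^2\geq0.
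\end{split}
\end{equation}
By Santal\'o's formula,
\begin{equation}\label{avgQ}
\int_\cG Q_\g(u\circ\g)\,d\mu\leq
\frac{|\Sp^n|}{2}\int_\Omega\big(|\nabla u|^2-(n+1)u^2\big).
\end{equation}
This proves the inequality.

Now suppose that $u>0$ is a Dirichlet eigenfunction with eigenvalue $n+1$.
Apply \eqref{forms} to $(u-\e)_+\circ\g$ and let $\e\to0$. We see that
\eqref{forms} holds for $b=u\circ\g$ on almost every $\g$. The right side
of \eqref{avgQ} vanishes, so for almost every $\g$ both inequalities in
\eqref{forms} are equalities. The first forces $P_\g=1$. The second then
says that $u\circ\g$ minimizes $\int(b')^2-b^2$ under compactly supported
variations, so $(u\circ\g)''=-u\circ\g$. By continuity $\Hess u=-ug$.

We finish as in the theorems of Obata and Reilly. Let $o$ be a maximum
point of $u$. Along each geodesic from $o$ we have $u=u(o)\cos r$, so each
such geodesic is defined exactly for $r<\pi/2$. The image of $\exp_o$ is
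open. It is also closed in $\Omega$, since $u\to0$ as $r\to\pi/2$. Thus
polar coordinates at $o$ cover $\Omega$. The equation for $u$ becomes
$\Hess r=\cot r\,(g-dr^2)$, which gives $g=dr^2+\sin^2r\,g_{\Sp^n}$.
\end{proof}

\section{Morrey's Inequality}\label{sec:morrey}

\subsection{The Profile of a Function}

In proving (a) we may change the sign of $u$, perturb it slightly in $C^1$,
subtract a small regular value, and shrink $\Omega$. So throughout this
section we assume the following. The set $\Omega$ is relatively compact in
a larger admissible manifold, $u$ is a Morse function near
$\overline\Omega$, $u>0$ in $\Omega$, and on $\partial\Omega$ we have $u=0$
and $du\neq0$. Put $T=\max u$. For $0\leq t<T$ let $A(t)$ be the area of
$\{u=t\}$, and define $f(t)$ and $\xi(t)$ by
\[
A=|\Sp^n|f^n,\qquad A\,\xi^{n/2}=\int_{\{u=t\}}|\nabla u|^{n/2}\,dA .
\]
Since $u$ is Morse, these functions are continuous, positive and bounded
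on $[0,T)$. We write $dr$ for the measure $dt/\xi(t)$ on $[0,T)$. For a
function $a(t)$ we put $a_r=\xi\,da/dt$. The coarea formula and the
monotonicity of power means give
\begin{equation}\label{means}
\int A\,dr\leq\Vol\Omega,\qquad
\int\xi^pA\,dr\leq\int_\Omega|\nabla u|^p\quad\text{for }p\geq\frac{n+2}2 .
\end{equation}
For $\tau\geq0$ define
\[
\eta=(1+\tau f^2)^{-1},\qquad
m(\tau)=\int\eta^{\frac{n+2}2}A\,dr=V_0\,\lambda(\tau)^{n+1},
\]
where the last equality defines $\lambda(\tau)>0$. Part (a) will follow
from the next proposition.

\begin{proposition}\label{prop:monotone}
$\dfrac{d}{d\tau}\lambda(\tau)^{-2}\geq1$ for all $\tau\geq0$.
\end{proposition}

We deduce it from a weighted version of part (b).

\begin{proposition}\label{prop:radial}
Let $a$ be a Lipschitz function on $[0,T]$ that is constant near $T$, with
$a(0)=0$. Then for each $\tau\geq0$,
\begin{equation}\label{radial}
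(n+1)\int a^2\eta^{\frac{n+2}2}A\,dr
\leq\lambda^2\int a_r^2\,\eta^{\frac{n-2}2}A\,dr .
\end{equation}
\end{proposition}

\subsection{Ranking the Crests}

Almost every geodesic of $\Omega$ is a segment whose closure avoids the
critical points of $u$ and on which $u\circ\g$ has only nondegenerate
critical points. To see the second property, note that the unit vectors
tangent to the regular parts of the level sets form a manifold of dimension
$2n$. Apply Sard's theorem to its projection to local cross sections of the
flow. For such a geodesic we may speak of the crests of $U=u\circ\g$. The
\textit{height} of a crest is the maximum of $U$ on it.

For $0\leq t\leq\delta$ put
\[
\cN(t,\delta)=\int_\cG
\#\{\text{crests at level $t$ of height at least $\delta$}\}\,d\mu .
\]
This function is nonincreasing in $\delta$. It is nondecreasing in $t$,
because a crest of height at least $\delta$ contains such a crest at every
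higher level up to $\delta$. Up to a null set of geodesics, the crests at
level $t$ correspond bijectively to the upward crossings of $\{u=t\}$, and
also to the downward ones. Hence $\cN(t,t)=b_nA(t)$, where $b_n$ is the
volume of the unit ball in $\R^n$.

Define the \textit{rank} $c\geq0$ of a crest at level $t$ with height
$\delta$ by
\[
b_n|\Sp^n|\,c^n=\cN(t,\delta).
\]
The rank is bounded, and it is nonincreasing with respect to inclusion of
crests. Each crossing of a level set inherits the rank of the crest that it
bounds.

\begin{lemma}\label{lem:rank}
With respect to the flux measure on the crossings of $\{u=t\}$, the
functions $c$ and $f(t)\sin\theta$ have the same distribution.
\end{lemma}

\begin{proof}
For each $\delta$, the geodesics tangent to $\{u=\delta\}$ form a null set.
So the distribution of the height has no atoms, and $c^n$ is uniformly
distributed on $[0,f(t)^n]$. The angle $\theta$ has density proportional to
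$\cos\theta\sin^{n-1}\theta$, so $\sin^n\theta$ is uniformly distributed on
$[0,1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:radial}]
On $\overline\Omega$, away from the maxima of $u$, put
\[
\rho=|\nabla u|\,\frac{\eta(u)}{\xi(u)},\qquad W=\rho^{\frac{n+2}2}.
\]
By the coarea formula and the definition of $\xi$, for every function
$\phi(t)\geq0$,
\begin{equation}\label{massW}
\int_\Omega\phi(u)\,W=\int\phi\,\eta^{\frac{n+2}2}A\,dr.
\end{equation}
On almost every geodesic we apply Proposition~\ref{prop:crest} in the time
$\int\rho\,ds$, with the kernel given by Lemma~\ref{lem:kernel} and with
\[
\Lambda=\lambda\,(1+\tau c^2)^{-1/2}.
\]
In the original time, and writing $a$ for $a\circ u\circ\g$, the result is
\begin{multline}\label{onechord}
\int\Big(\alpha\ell^{n+3}\frac{(a')^2}{\rho}-\beta\ell^{n+1}a^2\rho\Big)ds\\
+\frac1\kappa\iint a(s)^2\,W(\g(s))\,W(\g(s'))\,J_\g(s,s')\,ds\,ds'\geq0.
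\end{multline}

We integrate this over $\cG$. By \eqref{polar} and \eqref{massW}, the
second term contributes at most
\[
\frac{2m}{\kappa}\int a^2\eta^{\frac{n+2}2}A\,dr
=|\Sp^n|\,\lambda^{n+1}\int a^2\eta^{\frac{n+2}2}A\,dr.
\]
In the first term, Santal\'o's formula and the coarea formula apply, and
the factors of $|\nabla u|$ cancel. Its contribution is
\[
\int\bigg(\frac{\alpha a_r^2}{\eta}\int\ell^{n+3}\cos\theta\,d\nu_t
-\beta a^2\eta\int\frac{\ell^{n+1}}{\cos\theta}\,d\nu_t\bigg)dr,
\]
where $\nu_t$ is the flux measure of $\{u=t\}$.

Now $\ell$ is a nonincreasing function of $c$. By Lemma~\ref{lem:rank} and
the Hardy--Littlewood rearrangement inequality, replacing $c$ by
$f\sin\theta$ can only increase the first inner integral and can only
decrease the second. To evaluate the resulting integrals, recall that for a
positive definite matrix $B$ the mean of $\langle Bv,v\rangle^{-(n+1)/2}$
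over $\Sp^n$ is $(\det B)^{-1/2}$. Use this identity and its derivative
with respect to $B_{11}$, at
$B=\operatorname{diag}(1,\eta^{-1},\dots,\eta^{-1})$. There
$\langle Bv,v\rangle=1+\tau f^2\sin^2\theta$, and we obtain
\[
\int\ell^{n+3}\cos\theta\,d\nu_t
\leq\frac{|\Sp^n|\,\lambda^{n+3}\eta^{n/2}A}{n+1},\qquad
\int\frac{\ell^{n+1}}{\cos\theta}\,d\nu_t
\geq|\Sp^n|\,\lambda^{n+1}\eta^{n/2}A .
\]
Collecting terms and dividing by $|\Sp^n|\lambda^{n+1}$ gives
\[
\frac{\lambda^2}{2}\int a_r^2\,\eta^{\frac{n-2}2}A\,dr
+(1-\beta)\int a^2\eta^{\frac{n+2}2}A\,dr\geq0,
\]
which is \eqref{radial}.
\end{proof}

\subsection{The Differential Inequality}

\begin{proof}[Proof of Proposition \ref{prop:monotone}]
Fix $\tau$. Define a decreasing $C^1$ diffeomorphism
$\varphi:[0,T)\to(0,\pi/2]$ by
\[
|\Sp^n|\,\lambda^{n+1}\int_0^{\varphi(t)}\sin^n x\,dx
=\int_t^T\eta^{\frac{n+2}2}A\,dr .
\]
Put $h=f\sqrt\eta/\lambda$ and $w=(\sin\varphi/h)^{2n}$. Then
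$|\varphi_r|=w^{-1/2}\eta/\lambda$. In the rest of this proof all integrals
are over $0<\varphi<\pi/2$. Inequality \eqref{radial} becomes
\begin{equation}\label{radial2}
(n+1)\int a^2\sin^n\varphi\,d\varphi
\leq\int\frac{a_\varphi^2}{w}\,\sin^n\varphi\,d\varphi .
\end{equation}

Choose $a$ with $a(\pi/2)=0$, with $a_\varphi=-w\sin\varphi$ for
$\varphi>\e$, and with $a_\varphi=0$ for $\varphi<\e$. The right side of
\eqref{radial2} is then $E=\int_{\varphi>\e}w\sin^{n+2}\varphi\,d\varphi$.
Put $S=\int\sin^{n+2}\varphi\,d\varphi$. Integration by parts gives
\[
\int a\cos\varphi\sin^n\varphi\,d\varphi=\frac E{n+1},\qquad
\int\cos^2\varphi\sin^n\varphi\,d\varphi=\frac S{n+1}.
\]
By the Cauchy--Schwarz inequality and \eqref{radial2}, $E^2\leq ES$.
Letting $\e\to0$ gives $\int w\sin^{n+2}\varphi\,d\varphi\leq S$. Jensen's
inequality for the convex decreasing function $w^{-1/n}$ now yields
\[
\int h^2\sin^n\varphi\,d\varphi=\int w^{-1/n}\sin^{n+2}\varphi\,d\varphi
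\geq S=\frac{n+1}{n+2}\int\sin^n\varphi\,d\varphi .
\]
Since $\partial_\tau\eta=-f^2\eta^2=-\lambda^2h^2\eta$, it follows that
\[
-\frac{m'(\tau)}{m(\tau)}=\frac{n+2}{2}\,\lambda^2\,
\frac{\int h^2\sin^n\varphi\,d\varphi}{\int\sin^n\varphi\,d\varphi}
\geq\frac{n+1}{2}\,\lambda^2 .
\]
As $m=V_0\lambda^{n+1}$, this says that $(\lambda^{-2})'\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sobolev}(a)]
Scale so that $R=1$. By \eqref{means}, $\lambda(0)\leq1$. So
Proposition~\ref{prop:monotone} gives $m(\tau)\leq V_0(1+\tau)^{-(n+1)/2}$.
The substitution $\tan y=\sqrt{1+\tau}\,\tan x$ shows that this inequality
can be written as
\begin{equation}\label{compare}
\int\frac{f^n\,dr}{(1+\tau f^2)^{(n+2)/2}}
\leq\int_0^{\pi/2}\frac{\sin^nx\,dx}{(1+\tau\sin^2x)^{(n+2)/2}},
\qquad\tau\geq0 .
\end{equation}
Let $q=n/(p-1)\in(0,1)$. For $y>0$, the integral
\[
\int_0^\infty\tau^{\frac{n+q}2-1}(1+\tau y^2)^{-\frac{n+2}2}\,d\tau
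\]
converges and equals a positive constant times $y^{-n-q}$. Integrating
\eqref{compare} against $\tau^{(n+q)/2-1}d\tau$ therefore gives
\[
\int f^{-q}\,dr\leq\int_0^{\pi/2}(\sin x)^{-q}\,dx .
\]
Finally, by H\"older's inequality and \eqref{means},
\[
T=\int\xi\,dr
\leq\Big(\int\xi^pA\,dr\Big)^{\frac1p}
\Big(\int A^{-\frac1{p-1}}dr\Big)^{1-\frac1p}
\leq\|\nabla u\|_{L^p}\,|\Sp^n|^{-\frac1p}
\Big(\int f^{-q}dr\Big)^{1-\frac1p}.
\]
The last two displays prove (a).
\end{proof}

\section{Sharpness for Asymptotically Hyperbolic Metrics}\label{sec:AH}

Let $r$ denote the distance from the pole of the unit hemisphere. The
function $\int_r^{\pi/2}(\sin x)^{-n/(p-1)}dx$ gives equality in (a), and
$\cos r$ gives equality in (b). Both can be approximated, in the relevant
norms, by smooth functions supported in smaller caps. So the last assertion
of Theorem~\ref{thm:sobolev} follows from the next proposition. Its proof
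uses the construction of \cite{Gul} and \cite{EG}, with a much more
negatively curved exterior.

\begin{proposition}
For each $r_0\in(0,\pi/2)$ there is a simple AH manifold of dimension $n+1$
containing a domain homothetic to the cap of radius $r_0$ in $\Sp^{n+1}$.
\end{proposition}

\begin{proof}
Fix $r_1\in(r_0,\pi/2)$ and $k>\tan r_1$, and let $N\geq k$ be large.
Choose a smooth nonincreasing function $K(r)$ that equals $1$ for
$r\leq r_0$ and $-N^2$ for $r\geq(r_0+r_1)/2$. Let $\cA''+K\cA=0$, with
$\cA(0)=0$ and $\cA'(0)=1$. Put $g=dr^2+\cA^2g_{\Sp^n}$ on $\R^{n+1}$. For
large $r$, the function $\cA$ is a linear combination of $e^{\pm Nr}$.
Hence $N^2g$ is AH, with defining function $e^{-Nr}$.

By Sturm comparison, $\cA\geq\sin r$ and $\cA'/\cA\geq\cot r$ for
$r\leq r_1$. For $r\geq r_1$ we have $\cA\geq\sin r_0$ and
$\cA'/\cA\geq N\tanh(N(r_1-r_0)/2)$. In particular $\cA'/\cA$ has a
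positive lower bound. Along geodesics, $r''=(\cA'/\cA)(1-(r')^2)$, so $r$
is convex and $g$ is non-trapping. The sectional curvatures are convex
combinations of $K$ and $\cA^{-2}-(\cA'/\cA)^2$. They are therefore at most
$1$ everywhere and, if $N$ is large enough, at most $-k^2$ for $r\geq r_1$.

In the ball $\{r\leq r_1\}$ we have $(\cos r)''\leq-\cos r$ along
geodesics. Parametrize a geodesic so that $r$ is minimal at $t=0$. Then
$\cos r\leq\cos t$ as long as it stays in the ball, so it lies outside the
ball for $|t|>r_1$. Let $y$ be the even $C^1$ function that equals $\cos t$
for $|t|\leq r_1$ and solves $y''=k^2y$ for $|t|>r_1$. Since $k>\tan r_1$,
it is positive and grows exponentially in both directions.

Suppose that a normal Jacobi field $Y$ vanishes at two points, or tends to
zero at both ends. The curvature bounds and integration by parts, between
the zeros or over $\R$, give
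\[
\int\Big|Y'-\frac{y'}{y}\,Y\Big|^2dt\leq0 .
\]
So $Y/y$ is parallel, and $Y=0$. Thus there are neither interior nor
boundary conjugate points.
\end{proof}

\end{document}
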